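\documentclass[12pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tM}{\widetilde{M}}
\newcommand{\Ep}{E_t^{\perp}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title[Non-$\Gamma$ and primeness from non-microstates entropy dimension]{Non-$\Gamma$ and primeness when the non-microstates free entropy dimension exceeds one}
\author{Claude}
\date{Autonomous unpublished manuscript}
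\subjclass[2020]{46L54; Secondary 46L10}
\keywords{Property $\Gamma$, prime factors, free Fisher information, non-microstates free entropy dimension}

\begin{abstract}
We prove that every finite tuple of self-adjoint generators of a diffuse tracial von Neumann algebra $M$ has non-microstates free entropy dimension $1$ if $M$ is amenable, has property $\Gamma$, is a tensor product of two diffuse algebras, or is a factor with property (T). The same holds if $M$ has a Cartan subalgebra and the weak$^*$ completely bounded approximation property. In particular, $n\geq 2$ self-adjoints with finite non-microstates free entropy generate a prime $\mathrm{II}_1$ factor without property $\Gamma$. No embeddability assumption is needed.
\end{abstract}
\maketitle

\section*{\textsc{Introduction}}

Voiculescu attached two entropies to a tuple $X=(X_1,\dots,X_n)$ of self-adjoints generating a tracial von Neumann algebra $M$. The microstates entropy $\chi$ comes with a dimension $\delta_0$, which is at most $1$ when $M$ has property $\Gamma$ or a Cartan subalgebra \cite{Vo3}, is hyperfinite \cite{Ju}, is not prime \cite{Ge}, or has property (T) \cite{JS}. The non-microstates entropy $\chi^*$ of \cite{Vo5} is an integral of the free Fisher information $\Phi^*$ along a free Brownian motion. It dominates $\chi$ \cite{BCG}, but the two are now known to differ, even when both are finite \cite{OA,Je}. The results above therefore do not settle what a lower bound on $\chi^*$ implies for $M$.

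Dabrowski \cite{Da} proved, for $n\geq2$, that $M$ is a factor without property $\Gamma$ if $\Phi^*(X)<\infty$. Under the weaker assumption $\chi^*(X)>-\infty$ he obtained factoriality. Dabrowski and Ioana \cite{DI} proved primeness when $\Phi^*(X)<\infty$ and $n\geq3$, and absence of Cartan subalgebras for Lipschitz conjugate variables. They recorded as an open problem whether non-$\Gamma$, primeness and absence of Cartan subalgebras follow from $\chi^*(X)>-\infty$. Charlesworth and Nelson \cite{CN2} deduced non-$\Gamma$ and primeness from a free Stein dimension larger than $1$, provided the algebra of polynomials in $X$ contains a non-amenability set. More recently, Major and Shlyakhtenko \cite{MaS} showed, for algebras with property $\Gamma$ or a Cartan subalgebra, that the Fisher information of a semicircular perturbation \emph{relative to a suitable diffuse abelian algebra} is maximal. Since conditioning increases Fisher information, this gives no lower bound on $\Phi^*$ itself.

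In this note we answer the question of \cite{DI} for property $\Gamma$ and for primeness, under an assumption much weaker than finite entropy. Let $S=(S_1,\dots,S_n)$ be a standard semicircular system free from $M$. Following \cite{CS}, put
\begin{align*}
\delta^*(X)&=n-\liminf_{t\to0}\frac{\chi^*(X+\sqrt t S)}{\log\sqrt t},\\
\delta^\star(X)&=n-\liminf_{t\to0}\,t\,\Phi^*(X+\sqrt tS).
\end{align*}
Our main result (Theorem \ref{main}) is that
\[
\lim_{t\to0}\,t\,\Phi^*(X+\sqrt tS)=n-1,\qquad\text{hence}\qquad\delta^*(X)=\delta^\star(X)=1,
\]
for \emph{every} generating tuple of a diffuse algebra which is amenable, has property $\Gamma$, is a tensor product of diffuse algebras, or is a factor with property (T). The hypothesis $\Phi^*(X)<\infty$ in the non-$\Gamma$ theorem of \cite{Da} can thus be replaced by $\delta^\star(X)>1$, and this threshold is optimal. For Cartan subalgebras our answer is only partial: we need a weak compactness assumption, which is automatic under the weak$^*$ completely bounded approximation property.

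Here is the idea. Let $E_t$ be the conditional expectation onto $W^*(X+\sqrt tS)$. The estimate of \cite[Section 3]{Da} controls $E_t(Z)$ for $Z$ commuting with $X$. It does not rule out central sequences, because $E_t$ might erase them for each fixed $t$. One needs to understand the erased part $Z-E_t(Z)$. We show that it generates a coarse bimodule over $W^*(X+\sqrt tS)$. The maps $1-E_t$ then behave like the approximate derivations of Peterson's $L^2$-rigidity theory \cite{Pe}, although we have no closable derivation on $M$ at our disposal. Spectral gap forces $E_t$ to converge uniformly on the unit ball of the non-amenable part of $M$. A separate argument turns this convergence into the exact constant $n-1$, and also handles the amenable part, where uniform convergence is not available.

The first section proves the coarseness statement, using a free Brownian bridge. The second contains the computation of the dimension and the main result. The third gives the consequences for finite entropy. Once the first section is in place, the arguments of Section \ref{rigid} are adaptations of known ones, due to Popa \cite{Po2}, Peterson \cite{Pe} and Ozawa--Popa \cite{OP,OP2}. We include them because our deformation is not of the type considered there.

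\section{\textsc{Coarseness of semicircular perturbations}}

We keep the following notation throughout:
\[
M=W^*(X),\qquad\tM=W^*(X,S),\qquad N_t=W^*(X+\sqrt tS).
\]
We write $E_t$ for the trace preserving conditional expectation of $\tM$ onto $N_t$ and for its extension to $L^2(\tM)$, and $\Ep=1-E_t$. Scalar products are linear in the first variable. By \cite[Corollary 3.9]{Vo5}, the conjugate variables of $X+\sqrt tS$ are $t^{-1/2}E_t(S_i)$. Hence
\begin{equation}\label{fisher}
n-t\Phi^*(X+\sqrt tS)=\sum_i\langle\Ep S_i,S_i\rangle,\qquad\Ep X_i=-\sqrt t\,\Ep S_i,
\end{equation}
the second equality because $X_i+\sqrt tS_i\in N_t$.

A bimodule over a tracial algebra $P$ is called \emph{coarse} if it embeds in $L^2(P)\otimes L^2(P)\otimes\ell^2$. A vector $\xi$ in a $P$-$Q$ bimodule is \emph{subtracial} if $\|a\xi\|\leq\|a\|_2$ and $\|\xi b\|\leq\|b\|_2$ for all $a\in P$, $b\in Q$. In that case $\xi b$ is defined by continuity for $b\in L^2(Q)$.

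To compare different times, let $B_t=(B_t^{1},\dots,B_t^{n})$ be a free Brownian motion free from $M$. Let $\mathcal M$ be the algebra generated by $M$ and all the $B_t$, and put $Y_t=X+B_t$ and
\[
\cN_t=W^*(Y_u:u\geq t)\ \subset\ \mathcal P_t=W^*(X,B_u:u\geq t).
\]
Both families decrease with $t$. Let $\cE_t$ be the projection of $L^2(\mathcal M)$ onto $L^2(\cN_t)$.

There is a trace preserving isomorphism $\pi_t:\tM\to W^*(X,B_t)$ which fixes $X$ and sends $\sqrt tS$ to $B_t$. The algebra $\cN_t$ is generated by $\pi_t(N_t)$ and the increments $B_u-B_t$, $u\geq t$, and these increments are free from $\pi_t(\tM)$. Therefore
\begin{equation}\label{markov}
\cE_t\circ\pi_t=\pi_t\circ E_t .
\end{equation}
It follows that, for $x\in M$,
\begin{equation}\label{monotone}
t\mapsto\|\Ep x\|_2\ \text{ is nondecreasing, and }\ \lim_{t\to0}\|\Ep x\|_2=0.
\end{equation}
For the limit, note that $\|\Ep P(X)\|_2\leq\|P(X)-P(X+\sqrt tS)\|_2$ for a polynomial $P$, and use density.

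Call $t>0$ \emph{regular} if $\cE_s\to\cE_t$ strongly as $s\uparrow t$. The projections $\lim_{s\uparrow t}\cE_s-\cE_t$ are mutually orthogonal and $L^2(\mathcal M)$ is separable. So all but countably many $t$ are regular.

\begin{theorem}\label{coarse}
Let $X$ be any tuple of self-adjoints. For every regular $t$, the $N_t$-bimodule $L^2(\tM)\ominus L^2(N_t)$ is coarse.
\end{theorem}

\begin{proof}
By polar decomposition, the closure of the image of a coarse bimodule under a bounded bimodular map is coarse. Hence $L^2(\mathcal M)$ has a largest coarse closed $\cN_r$-subbimodule $C_r$, and $C_r$ is invariant under all bounded $\cN_r$-bimodular operators. A vector $\zeta$ belongs to $C_r$ as soon as $a\otimes b^{\op}\mapsto\langle a\zeta b,\zeta\rangle$ extends to a normal functional on $\cN_r\bar\otimes\cN_r^{\op}$. A coarse bimodule remains coarse over a subalgebra, so $C_q\subset C_r$ for $q\leq r$.

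Fix $t>0$. We claim that every monomial $G$ in the $2n$ letters $X_i,Y_t^i$ satisfies
\begin{equation}\label{claim}
G\in L^2(\cN_s)+C_r\qquad\text{for all }0<s<r\leq t.
\end{equation}
We use induction on the degree, the case $G=1$ being trivial. Suppose \eqref{claim} holds for $G$. Fix $0<s<r\leq t$ and choose $q\in(s,r)$. Then $G$ lies in $L^2(\cN_s)+C_q$. This subspace is stable under right multiplication by $\cN_q$ and is contained in $L^2(\cN_s)+C_r$. Thus
\begin{equation}\label{GY}
GY_u^i\in L^2(\cN_s)+C_r\qquad\text{for all }u\geq q.
\end{equation}
This settles $GY_t^i$. For $GX_i$, consider the Brownian bridge
\[
\beta_i=B_q^i-\frac qrB_r^i.
\]
It is orthogonal to $B_u^j$ for all $j$ and all $u\geq r$. As these variables are jointly semicircular and jointly free from $M$, the centered variable $\beta_i$ is free from $\mathcal P_r$. Now $G\in\mathcal P_t\subset\mathcal P_r$, so for $a,b\in\cN_r$,
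\[
\langle aG\beta_ib,G\beta_i\rangle=\tau(\beta_i\,G^*aG\,\beta_i\,b)=\tau(\beta_i^2)\,\tau(G^*aG)\,\tau(b).
\]
Hence $G\beta_i\in C_r$. Finally,
\[
\Big(1-\frac qr\Big)GX_i=GY_q^i-\frac qr\,GY_r^i-G\beta_i ,
\]
which belongs to $L^2(\cN_s)+C_r$ by \eqref{GY}. This proves the claim.

For $s<t$, the operator $1-\cE_s$ is $\cN_t$-bimodular and vanishes on $L^2(\cN_s)$. So \eqref{claim} with $r=t$ gives $(1-\cE_s)G\in C_t$. If $t$ is regular we let $s\uparrow t$ and get $(1-\cE_t)G\in C_t$. The monomials $G$ span a dense subspace of $L^2(\pi_t(\tM))$, and $C_t$ is coarse over $\pi_t(N_t)\subset\cN_t$. We conclude by \eqref{markov}.
\end{proof}

\begin{remark}
The reversed filtration $(\cN_t)$ was studied by Dabrowski in \cite{Da2}. He proved that the conjugate variables of $Y_t$ lie in the domain of the closed free difference quotient for almost every $t$. This first order regularity is the closest antecedent of Theorem \ref{coarse} that we know. We do not use it.
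\end{remark}

We now put the theorem in the form needed later, which is modeled on the estimates of \cite{Pe}. Let $\mathcal C=L^2(\tM)\otimes L^2(\tM)\otimes\ell^2$, with $\tM$ acting on the left on the first factor and on the right on the second. If $\cK$ is an auxiliary Hilbert space, operators on $L^2(\tM)$ or $\mathcal C$ are tacitly tensored with $1_{\cK}$.

\begin{proposition}\label{D}
For every regular $t$ there is a bounded $N_t$-bimodular map $D_t:L^2(\tM)\to\mathcal C$ such that $\|D_t\eta\|=\|\Ep\eta\|$ for all $\eta\in L^2(\tM)\otimes\cK$. If $\eta$ is subtracial over $\tM$, then so is $D_t\eta$, and for all contractions $a,b\in\tM$,
\begin{equation}\label{almost}
\|D_t(a\eta b)-a(D_t\eta)b\|\leq2\|\Ep a\|_2+2\|\Ep b\|_2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $D_t$ be $\Ep$ followed by a bimodular isometry of $L^2(\tM)\ominus L^2(N_t)$ into $L^2(N_t)\otimes L^2(N_t)\otimes\ell^2\subset\mathcal C$. Let $\eta$ be subtracial and $\zeta=D_t\eta$. For $x\in\tM$ put $h=E_t(x^*x)^{1/2}\in N_t$. Since the first leg of $\zeta$ lies in $L^2(N_t)$,
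\[
\|x\zeta\|=\|h\zeta\|=\|D_t(h\eta)\|\leq\|h\|_2=\|x\|_2 .
\]
The right action is treated in the same way. Both $\|a\eta b-E_t(a)\eta E_t(b)\|$ and $\|a\zeta b-E_t(a)\zeta E_t(b)\|$ are therefore at most $\|\Ep a\|_2+\|\Ep b\|_2$. As $D_t$ is an $N_t$-bimodular contraction, \eqref{almost} follows.
\end{proof}

\section{\textsc{Entropy dimension one}}

In this section $M$ is diffuse. For a von Neumann subalgebra $A\subset M$, not necessarily unital, put
\[
\varepsilon_t(A)=\sup\{\|\Ep x\|_2:x\in A,\ \|x\|\leq1\}.
\]
We say that $A$ is \emph{rigid} if $\varepsilon_t(A)\to0$ as $t\to0$. By \eqref{monotone} it is enough to check this along regular times.

We write $M=Mz\oplus Mp$, where $z$ and $p=1-z$ are the central projections such that $Mz$ is amenable and $Mp$ has no amenable direct summand.

\subsection{Two preliminaries}

Let $\cF\subset L^2(\tM)$ be the closed span of the vectors $aS_jb$, with $a,b\in M$ and $1\leq j\leq n$. By freeness, $aS_jb\mapsto(a\otimes b)e_j$ identifies $\cF$ with the $M$-bimodule $(L^2(M)\otimes L^2(M))^n$.

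We first remove from $S$ its component along the tuples of commutators $([X_i,y])_i$. This component accounts for exactly one dimension. Solutions of the equation $\sum_i[X_i,T_i]=0$ also underlie the upper bounds for $\delta^\star$ in \cite{CS}.

\begin{lemma}\label{split}
There are $T_1,\dots,T_n\in\cF$ such that $\sum_i[X_i,T_i]=0$ and, as $t\to0$,
\[
n-t\Phi^*(X+\sqrt tS)=1+\sum_i\langle\Ep S_i,T_i\rangle+o(1).
\]
\end{lemma}

\begin{proof}
Define $d:\cF\to\cF^n$ by $dy=([X_i,y])_i$, so that $d^*(y_1,\dots,y_n)=\sum_i[X_i,y_i]$. Write $S=S'+T$ with $S'\in\overline{d\cF}$ and $d^*T=0$. By \eqref{fisher}, it suffices to prove that $\langle S,S'\rangle=1$ and $\langle E_tS,S'\rangle\to0$.

Let $\mathcal A=M\bar\otimes M^{\op}$. Then $\cF$ is a sum of $n$ copies of $L^2(\mathcal A)$, and $S_j$ is the vector $1$ of the $j$-th copy. The map $d$ is the action of the column $(X_i\otimes1-1\otimes X_i^{\op})_i$ over $\mathcal A$. Let $v=(v_i)_i$ be the partial isometry in the polar decomposition of this column. No nonzero Hilbert--Schmidt operator commutes with the diffuse algebra $M$, so $d$ is injective and $v^*v=1$. The projection onto $\overline{d\cF}$ is the matrix $(v_iv_j^*)_{i,j}$. Therefore
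\[
\langle S,S'\rangle=\sum_i(\tau\otimes\tau)(v_iv_i^*)=(\tau\otimes\tau)(v^*v)=1.
\]

Next put $y_i=X_i+\sqrt tS_i$ and $J_i=t^{-1/2}E_tS_i$. We recall the proof of Voiculescu's identity $\sum_i[y_i,J_i]=0$. If $w$ is a monomial in the $y_i$, the defining relation of conjugate variables gives
\[
\sum_i\tau(J_i[w,y_i])=\sum_i\sum_{w=w'y_iw''}\big(\tau(w')\tau(y_iw'')-\tau(w'y_i)\tau(w'')\big).
\]
The right side telescopes to $\tau(1)\tau(w)-\tau(w)\tau(1)=0$, which proves the identity. It yields
\[
\sum_i[X_i,E_tS_i]=-\sqrt t\sum_i[S_i,E_tS_i],
\]
so $|\langle E_tS,dy\rangle|\leq4n\sqrt t\,\|y\|_2$ for $y\in\cF$. Since $\|E_tS_i\|_2\leq1$ and $S'\in\overline{d\cF}$, we get $\langle E_tS,S'\rangle\to0$.
\end{proof}

The second preliminary gives two situations in which $T$ is asymptotically orthogonal to commutators.

\begin{lemma}\label{ortho}
For $t>0$, let $\xi_t$ be a subtracial vector in an $M$-$\tM$ bimodule $\cH_t$, with $\sum_i\|[X_i,\xi_t]\|^2=O(t)$ as $t\to0$. Assume one of the following:
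\begin{enumerate}
\item[(i)] $\sup_{u\in\cU(M)}\|[u,\xi_t]\|\to0$;
\item[(ii)] $\cH_t=L^2(M)\otimes L^2(\tM)$ for all $t$.
\end{enumerate}
Then $\sum_i\langle[X_i,\xi_t],\xi_tT_i\rangle=o(\sqrt t)$.
\end{lemma}

\begin{proof}
We shall construct $M$-bimodular contractions $V_t:\cF\to\cH_t$ such that
\begin{equation}\label{V}
\|V_ty-\xi_ty\|\to0\qquad\text{for all }y\in\cF.
\end{equation}
This is enough. Indeed,
\[
\sum_i\langle[X_i,\xi_t],V_tT_i\rangle=\Big\langle\xi_t,V_t\Big(\sum_i[X_i,T_i]\Big)\Big\rangle=0,
\]
and replacing $V_tT_i$ by $\xi_tT_i$ changes the sum by $o(\sqrt t)$. Since $y\mapsto\xi_ty$ is also a contraction, we only need to check \eqref{V} for $y=aS_jb$.

(i) Let $\xi'_t$ be the vector of least norm in the closed convex hull of $\{u\xi_tu^*:u\in\cU(M)\}$. It is subtracial, it commutes with $M$, and $\|\xi_t'-\xi_t\|\to0$. Take $V_ty=\xi'_ty$.

(ii) First note that $\|[a,\xi_t]\|\to0$ for every $a\in M$. This is clear for polynomials in $X$, and subtraciality extends it to $M$.

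We use the Fock space model of the free product (see \cite{Sh}),
\[
L^2(\tM)=\bigoplus_{k\geq0}L^2(M)\otimes\big(\mathbb C^n\otimes L^2(M)\big)^{\otimes k}.
\]
Let $R(y)$ denote right multiplication by $y$, and let $r_j\zeta=\zeta\otimes e_j\otimes1$ be the right creation operators. Then
\begin{equation}\label{fock}
R(S_j)=r_j+r_j^*,\qquad r_i^*R(b)r_j=\delta_{ij}\tau(b)1\quad(b\in M).
\end{equation}
These operators act on the second factor of $\cH_t$, so they commute with the left action of $M$. Define
\[
V_t(aS_jb)=R(b)\,r_j(a\xi_t).
\]
For a finite sum $y=\sum_{j,l}a_{jl}S_jb_{jl}$, the relations \eqref{fock} and subtraciality give
\[
\|V_ty\|^2=\sum_j\Big\|\sum_la_{jl}\xi_t\otimes b_{jl}\Big\|^2\leq\sum_j\Big\|\sum_la_{jl}\otimes b_{jl}\Big\|^2=\|y\|_2^2 .
\]
So $V_t$ extends to a contraction on $\cF$, which is $M$-bimodular by its definition.

We claim that $\|r_j^*\xi_t\|\to0$. Let $u\in M$ be a Haar unitary. By \eqref{fock}, the operators $R(u^{-l})r_j$, $l\geq1$, are isometries with orthogonal ranges. Hence $\sum_{l\geq1}\|r_j^*(\xi_tu^l)\|^2\leq\|\xi_t\|^2\leq1$. On the other hand $\|r_j^*(u^l\xi_t)\|=\|r_j^*\xi_t\|$ and $\|[u^l,\xi_t]\|\to0$. Thus $L\limsup_{t\to0}\|r_j^*\xi_t\|^2\leq1$ for every integer $L$, which proves the claim.

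Finally,
\[
\xi_taS_jb-V_t(aS_jb)=R(b)\big((r_j+r_j^*)(\xi_ta-a\xi_t)+a\,r_j^*\xi_t\big)\longrightarrow0 .\qedhere
\]
\end{proof}

\subsection{A criterion for dimension one}

Let $e_t$ be the Jones projection of $N_t\subset\tM$. We view it as a vector of the $\tM$-bimodule $L^2(\langle\tM,e_t\rangle,\mathrm{Tr})$, where $\mathrm{Tr}(xe_ty)=\tau(xy)$. It is subtracial, and for $x,y\in\tM$,
\begin{equation}\label{jones}
\langle xe_ty,e_t\rangle=\tau(E_t(x)y),\qquad\|[x,e_t]\|^2=2\|\Ep x\|_2^2 .
\end{equation}

\begin{proposition}\label{criterion}
If $Mp$ is rigid, in particular if $p=0$, then $t\Phi^*(X+\sqrt tS)\to n-1$ as $t\to0$.
\end{proposition}

\begin{proof}
By \eqref{fisher} and \eqref{jones} we have $\|[X_i,e_t]\|^2\leq2t$ and
\[
\langle[X_i,e_t],e_tT_i\rangle=\langle E_tX_i-X_i,T_i\rangle=\sqrt t\,\langle\Ep S_i,T_i\rangle .
\]
Since $p$ and $z$ commute with $X$,
\[
\sqrt t\sum_i\langle\Ep S_i,T_i\rangle=\sum_i\langle[X_i,pe_t],pe_tT_i\rangle+\sum_i\langle[X_i,ze_t],ze_tT_i\rangle .
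\]
By Lemma \ref{split}, it suffices to show that both sums on the right are $o(\sqrt t)$.

For $u\in\cU(M)$ we have $[u,pe_t]=[pu,e_t]-[p,e_t]u$, whose norm is at most $2\sqrt2\,\varepsilon_t(Mp)$. So Lemma \ref{ortho}(i) applies to $pe_t$ and takes care of the first sum.

For the second sum we replace $ze_t$ by a vector of $L^2(M)\otimes L^2(\tM)$. By Connes' theorem \cite{Co}, $Mz$ is hyperfinite. Choose a finite dimensional subalgebra $Q_t\subset Mz$, with unit $z$, such that $\|E_{Q_t}(zX_i)-zX_i\|_2\leq t$ for all $i$. Consider the completely positive maps from $M$ to $\tM$ given by
\[
\varphi_t(a)=E_t(za),\qquad\psi_t(a)=E_t(E_{Q_t}(za)).
\]
They satisfy
\begin{equation}\label{close}
\begin{gathered}
\psi_t(1)=\varphi_t(1)\leq1,\qquad\tau\circ\psi_t=\tau\circ\varphi_t\leq\tau,\\
\|\psi_t(X_i)-\varphi_t(X_i)\|_2\leq t.
\end{gathered}
\end{equation}
By \eqref{jones}, $\langle a(ze_t)y,ze_t\rangle=\tau(\varphi_t(a)y)$ for $a\in M$ and $y\in\tM$.

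As $\psi_t$ is normal of finite rank, the positive functional $a\otimes y^{\op}\mapsto\tau(\psi_t(a)y)$ is a finite sum of products of normal functionals. It therefore extends to a normal positive functional on $M\bar\otimes\tM^{\op}$. So there is $\xi_t\in L^2(M)\otimes L^2(\tM)$ with
\[
\langle a\xi_ty,\xi_t\rangle=\tau(\psi_t(a)y).
\]
This vector is subtracial by \eqref{close}. Moreover,
\begin{align*}
\|[X_i,\xi_t]\|^2&=\tau(\psi_t(X_i^2))+\tau(\psi_t(1)X_i^2)-2\tau(\psi_t(X_i)X_i),\\
\langle[X_i,\xi_t],\xi_tT_i\rangle&=\langle\psi_t(X_i)-\psi_t(1)X_i,T_i\rangle ,
\end{align*}
and the same formulas hold for $ze_t$ with $\varphi_t$ in place of $\psi_t$. By \eqref{close}, each of these quantities differs by $O(t)$ from its counterpart for $ze_t$. Thus $\|[X_i,\xi_t]\|^2=O(t)$, and Lemma \ref{ortho}(ii) gives
\[
\sum_i\langle[X_i,ze_t],ze_tT_i\rangle=\sum_i\langle[X_i,\xi_t],\xi_tT_i\rangle+O(t)=o(\sqrt t).\qedhere
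\]
\end{proof}

\subsection{Three rigidity lemmas}\label{rigid}

The first lemma is Popa's spectral gap argument \cite{Po2}. We allow an auxiliary Hilbert space in order to cover weak compactness as well.

\begin{lemma}\label{gap}
Let $P\subset M$ be the von Neumann algebra generated by a subgroup $\mathcal G\subset\cU(M)$. Let $q$ be a central projection of $P$ such that $Pq$ has no amenable direct summand. Let $t_k\to0$ be regular times and let $\eta_k=q\eta_k\in L^2(\tM)\otimes\cK$ be subtracial vectors. Assume that for each $u\in\mathcal G$ there is a unitary $U$ on $\cK$ with
\[
\|u\eta_ku^*-(1\otimes U)\eta_k\|\to0.
\]
Then $\|E_{t_k}^\perp\eta_k\|\to0$.
\end{lemma}

\begin{proof}
The vectors $\zeta_k=D_{t_k}\eta_k\in\mathcal C\otimes\cK$ are subtracial. By \eqref{almost} and \eqref{monotone},
\[
\|q\zeta_k-\zeta_k\|\to0,\qquad\|u\zeta_ku^*-(1\otimes U)\zeta_k\|\to0\quad(u\in\mathcal G).
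\]
Fix a free ultrafilter $\omega$. Let $B(L^2(\tM))$ act on the first factor of $\mathcal C$, and define a positive functional on it by $\phi(\theta)=\lim_{k\to\omega}\langle\theta\zeta_k,\zeta_k\rangle$.

This action commutes with $1\otimes U$ and with right multiplication by $u$. Hence $\phi(u^*\theta u)=\phi(\theta)$ for $u\in\mathcal G$, that is, $\phi(x\theta)=\phi(\theta x)$ for $x$ in the span of $\mathcal G$. By subtraciality, both sides are bounded by $\|\theta\|\,\|x\|_2$. So the equality holds for all $x\in P$, and $\phi|_P$ is a normal trace.

If $s$ is the support of $\phi|_P$, then $s$ is central in $P$ and $\phi$ is a hypertrace for $Ps$. Thus $Ps$ is amenable \cite{Co}, and $sq=0$. We obtain $\lim_{k\to\omega}\|\zeta_k\|^2=\phi(q)=0$. Since $\omega$ is arbitrary and $\|\zeta_k\|=\|E_{t_k}^\perp\eta_k\|$, the lemma follows.
\end{proof}

The next two lemmas use the mixing property of the coarse bimodule, as in \cite{Pe}.

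\begin{lemma}\label{mixing}
Let $x,a_k,b_k$ be contractions in $M$ such that $a_k\to0$ weakly and $\|a_kxb_k-x\|_2\to0$. Then, for every regular $t$,
\[
\|\Ep x\|_2\leq2\sup_k\big(\|\Ep a_k\|_2+\|\Ep b_k\|_2\big).
\]
\end{lemma}

\begin{proof}
Let $c$ be the right side and $\zeta=D_tx$. We have $\langle a_k\zeta b_k,\zeta\rangle\to0$, as one sees by approximating $\zeta$ by sums of elementary tensors. By \eqref{almost},
\[
\|\zeta\|^2=\lim_k\langle D_t(a_kxb_k),\zeta\rangle\leq c\,\|\zeta\|.\qedhere
\]
\end{proof}

Recall that a subalgebra is \emph{regular} if its normalizer generates the ambient algebra.

\begin{lemma}\label{normalizer}
Let $q$ be a central projection of $M$ and let $A\subset Mq$ be a diffuse regular subalgebra with unit $q$. If $A$ is rigid, then so is $Mq$.
\end{lemma}

\begin{proof}
Fix a regular $t$ and put $\varepsilon=\varepsilon_t(A)$. Choose unitaries $a_k$ of $A$ tending weakly to $0$. If $u\in\cU(Mq)$ normalizes $A$, then $b_k=u^*a_k^*u\in A$ and $a_kub_k=u$. Lemma \ref{mixing} gives $\|\Ep u\|_2\leq4\varepsilon$.

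Put $\xi=qe_tq$. For such $u$,
\[
\|u\xi u^*-\xi\|=\|q[u,e_t]q\|\leq4\sqrt2\,\varepsilon .
\]
The vector $\xi'$ of least norm in the closed convex hull of the $u\xi u^*$ commutes with the normalizer of $A$, hence with $Mq$, and $\|\xi-\xi'\|\leq4\sqrt2\,\varepsilon$. For a contraction $x\in Mq$ we have
\[
[x,e_t]=[x,\xi-\xi']+xe_t(1-q)-(1-q)e_tx.
\]
Each of the last two terms has norm at most $\|[q,e_t]\|\leq\sqrt2\,\varepsilon$. By \eqref{jones}, $\|\Ep x\|_2\leq10\,\varepsilon$.
\end{proof}

\subsection{The main result}

We recall two definitions. An inclusion $A\subset M$ has the \emph{relative property (T)} \cite{Po1} if every sequence of normal, unital, trace preserving completely positive maps on $M$ that converges pointwise to the identity in $\|\cdot\|_2$ converges uniformly on the unit ball of $A$. For a $\mathrm{II}_1$ factor and $A=M$, this is property (T).

The inclusion is \emph{weakly compact} \cite{OP} if there is a net of unit vectors $\eta_\nu\in L^2(A\bar\otimes\bar A)_+$ such that, for all $a\in\cU(A)$, all $u\in\cU(M)$ normalizing $A$, and all $x\in A$,
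\begin{gather*}
\|(a\otimes\bar a)\eta_\nu-\eta_\nu\|\to0,\qquad\|\Ad(u\otimes\bar u)\eta_\nu-\eta_\nu\|\to0,\\
\langle(x\otimes1)\eta_\nu,\eta_\nu\rangle=\tau(x)=\langle\eta_\nu,(1\otimes\bar x)\eta_\nu\rangle .
\end{gather*}
By \cite[Theorem B]{Oz}, if $M$ has the weak$^*$ completely bounded approximation property (W$^*$CBAP), then every amenable subalgebra of $M$ is weakly compact.

\begin{theorem}\label{main}
Let $X=(X_1,\dots,X_n)$ be self-adjoints generating a tracial von Neumann algebra $M$. Assume one of the following, all subalgebras being unital:
\begin{enumerate}
\item[(a)] $M$ is diffuse and amenable;
\item[(b)] $M$ has a central sequence of unitaries tending weakly to $0$;
\item[(c)] $M$ is generated by two commuting diffuse subalgebras;
\item[(d)] $M$ has a diffuse regular subalgebra with the relative property (T);
\item[(e)] $M$ has a diffuse regular weakly compact subalgebra.
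\end{enumerate}
Then
\[
\lim_{t\to0}t\,\Phi^*(X+\sqrt tS)=n-1\qquad\text{and}\qquad\delta^*(X)=\delta^\star(X)=1.
\]
\end{theorem}

For a $\mathrm{II}_1$ factor, condition (b) is equivalent to property $\Gamma$ \cite{Dix}.

\begin{proof}
In every case $M$ is diffuse. The limit gives $\delta^\star(X)=1$. It also gives $\delta^*(X)=1$, because the integral defining $\chi^*$ yields
\[
\chi^*(X+\sqrt tS)=-\frac12\int_t^1\Phi^*(X+\sqrt sS)\,ds+O(1)\qquad(t\to0).
\]
By Proposition \ref{criterion}, it remains to show that $Mp$ is rigid, and we may assume $p\neq0$. This disposes of (a). Below, all times are regular.

\smallskip
(b) Let $(u_k)$ be the central sequence and put $c(t)=\sup_k\|\Ep(pu_k)\|_2$. We claim that $c(t)\to0$. Otherwise there are $t_j\to0$ and indices $k_j$ such that $\|E_{t_j}^\perp(pu_{k_j})\|_2$ is bounded away from $0$. By \eqref{monotone}, $k_j\to\infty$. This contradicts Lemma \ref{gap}, applied with $\mathcal G=\cU(M)$, $q=p$, $\cK=\mathbb C$ and $\eta_j=pu_{k_j}$.

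If $x\in Mp$ is a contraction, then $\|(pu_k)x(pu_k)^*-x\|_2\to0$. Lemma \ref{mixing} gives $\varepsilon_t(Mp)\leq4c(t)\to0$.

\smallskip
(c) Let $M_1,M_2$ be the two subalgebras. Let $q_i$ be the largest central projection of $M_i$ such that $M_iq_i$ has no amenable direct summand. Both $q_1$ and $q_2$ are central in $M$. The algebra $M(1-q_1)(1-q_2)$ is generated by two commuting hyperfinite algebras, so it is amenable. Thus $p\leq q_1\vee q_2$.

Lemma \ref{gap}, with $\mathcal G=\cU(M_1)$, $q=q_1$ and $\cK=\mathbb C$, applies to every sequence of contractions of $M_2q_1$. Hence $M_2q_1$ is rigid. If $q_1\neq0$, this algebra is diffuse and regular in $Mq_1$, so $Mq_1$ is rigid by Lemma \ref{normalizer}. By symmetry $Mq_2$ is rigid. A contraction $x\in Mp$ is the sum of the contractions $xq_1\in Mq_1$ and $x(1-q_1)\in Mq_2$. So $Mp$ is rigid.

\smallskip
(d) Let $A$ be the subalgebra. The maps $\phi_t=E_M\circ E_t|_M$ are normal, unital, trace preserving and completely positive. By \eqref{monotone} they converge pointwise to the identity. Since $\|\Ep x\|_2^2=\langle x-\phi_t(x),x\rangle$ for $x\in M$, the algebra $A$ is rigid. By Lemma \ref{normalizer}, so is $M$.

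\smallskip
(e) We adapt the argument of \cite{OP,OP2}. Let $A$ be the subalgebra, put $\cK=L^2(\bar M)$, and view the $\eta_\nu$ in $L^2(\tM)\otimes\cK$. For $x\in\tM$,
\[
\|x\eta_\nu\|^2=\langle E_A(x^*x)\eta_\nu,\eta_\nu\rangle=\|x\|_2^2 .
\]
As $\eta_\nu$ is self-adjoint, also $\|\eta_\nu x\|=\|x\|_2$. So the vectors $p\eta_\nu$ are subtracial. Put
\[
c(t)=\limsup_\nu\|\Ep(p\eta_\nu)\|.
\]

We claim that $c(t)\to0$. Suppose instead that $c(t_k)>c>0$ for some $t_k\to0$. Let $\mathcal G=\{u_1,u_2,\dots\}$ be a countable subgroup of the normalizer of $A$ which generates $M$. Choose $\nu_k$ such that
\[
\|E_{t_k}^\perp(p\eta_{\nu_k})\|>c,\qquad\|\Ad(u_l\otimes\bar u_l)\eta_{\nu_k}-\eta_{\nu_k}\|\leq1/k\quad(l\leq k).
\]
Since $p$ is central in $M$, the vectors $p\eta_{\nu_k}$ satisfy the hypotheses of Lemma \ref{gap} with $q=p$ and $U=\Ad(\bar u^*)$. This is a contradiction.

Now let $a\in\cU(A)$ and $b=ap$. For every vector $\eta$, bimodularity of $E_t$ gives
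\begin{equation}\label{leibniz}
\Ep(b)\,\eta=\Ep(b\eta)+E_t(b\,\Ep\eta)-E_t(b)\,\Ep\eta .
\end{equation}
Take $\eta=p\eta_\nu$. The left side then has norm $\|\Ep(b)p\|_2$. Moreover $\|b\eta-(1\otimes\bar a^*)\eta\|\to0$ along the net, so $\limsup_\nu\|\Ep(b\eta)\|\leq c(t)$. Therefore $\|\Ep(b)p\|_2\leq3c(t)$. Using \eqref{leibniz} once more, with $\eta=p\in L^2(\tM)$, we get
\[
\|\Ep(ap)\|_2\leq3c(t)+2\|\Ep p\|_2 .
\]
The right side does not depend on $a$ and tends to $0$. Every contraction of $A$ is a combination of four unitaries with coefficients of modulus $1/2$, so $Ap$ is rigid. It is diffuse and regular in $Mp$, and Lemma \ref{normalizer} concludes.
\end{proof}

\section{\textsc{Non-$\Gamma$ and primeness under finite non-microstates entropy}}

We first restate Theorem \ref{main} for factors.

\begin{corollary}\label{dim}
Suppose that $M=W^*(X_1,\dots,X_n)$ is a $\mathrm{II}_1$ factor and that $\delta^\star(X)>1$ or $\delta^*(X)>1$. Then $M$ does not have property $\Gamma$ (so it is not amenable), it is prime, and it does not have property (T). If $M$ has the W$^*$CBAP, then it has no diffuse regular amenable subalgebra, and in particular no Cartan subalgebra.
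\end{corollary}

\begin{proof}
Use (b), (c), (d) with $A=M$, and (e) together with \cite[Theorem B]{Oz}.
\end{proof}

\begin{corollary}\label{entropy}
Let $X_1,\dots,X_n$ be $n\geq2$ self-adjoints in a tracial $W^*$-probability space with $\chi^*(X_1,\dots,X_n)>-\infty$. Then $W^*(X_1,\dots,X_n)$ is a $\mathrm{II}_1$ factor satisfying all the conclusions of Corollary \ref{dim}.
\end{corollary}

\begin{proof}
If $t\Phi^*(X+\sqrt tS)$ stayed bounded away from $0$ near $t=0$, the integral defining $\chi^*(X)$ would be $-\infty$. Hence $\delta^\star(X)=n>1$. By the theorem of \cite[Section 3]{Da}, the equality $\delta^\star(X)=n\geq2$ implies that $W^*(X)$ is a factor. By subadditivity \cite{Vo5}, $\chi^*(X_1)>-\infty$, so the law of $X_1$ has no atom and the factor is of type $\mathrm{II}_1$. Corollary \ref{dim} applies.
\end{proof}

\begin{remark}
Finite Fisher information implies finite entropy \cite{Vo5}. So Corollary \ref{entropy} contains the non-$\Gamma$ theorem of \cite{Da}, and it extends the primeness statement of \cite[Corollary 1.2]{DI} under $\Phi^*(X)<\infty$ to the case $n=2$. The free Stein dimension of $X$ is at most $\delta^*(X)$ \cite{CN1}. For finitely generated algebras, Corollary \ref{dim} therefore removes the non-amenability set hypothesis from the non-$\Gamma$ and primeness statements of \cite[Section 5]{CN2}. Both \cite{DI} and \cite{CN2} also obtain failure of $L^2$-rigidity under their hypotheses, which we do not claim here.
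\end{remark}

\begin{remark}
We have not proved that $\chi^*(X)>-\infty$ excludes Cartan subalgebras in general, and this part of the question of \cite{DI} remains open. By Proposition \ref{criterion} and Lemma \ref{normalizer}, it would suffice to show that a Cartan subalgebra of a non-amenable factor is always rigid in the sense of Section 2. This would imply that the von Neumann algebra of a finitely generated icc group with positive first $\ell^2$-Betti number has no Cartan subalgebra, since generators of the group algebra then have $\delta^*>1$ \cite{MiS}. To our knowledge that statement is itself open.
\end{remark}

\end{document}
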